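\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Vh}{\mathbb V_h}
\newcommand{\Kh}{\mathbb K_h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\mh}{\mathfrak h}
\newcommand{\step}[1]{\smallskip\noindent\boxed{#1}\ }

\begin{document}

\title[Optimal solution of obstacle problems]{A multilevel method of optimal complexity for local and integro--differential obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

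\begin{abstract}
We construct a multilevel method for finite element discretizations of the obstacle problem. The operator may combine a second order elliptic part, the integral fractional Laplacian, and a drift. For every obstacle and every admissible initial guess the method converges at a rate that does not depend on the mesh. This holds in all dimensions and on all shape-regular meshes. On quasi-uniform meshes with $N$ vertices, and on a class of graded ones, a step costs $\mathcal O(N)$ operations and a bounded number of matrix--vector products. In particular, the classical obstacle problem is solved to discretization accuracy in $\mathcal O(N)$ operations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge1$, be a bounded Lipschitz polytope. Given a forcing term $f$ and an obstacle $\chi$, we are interested in the cost of computing a finite element approximation to the solution of
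\begin{equation}\label{eq:problem}
 \min\{\iota Lu+\boldsymbol\beta\cdot\nabla u+(-\Delta)^su-f,\ u-\chi\}=0\ \text{ in }\Omega,\qquad u=0\ \text{ in }\complement\Omega .
\end{equation}
Here $\iota\in\{0,1\}$, $L$ is a symmetric, coercive, second order operator in divergence form, $\boldsymbol\beta$ is a smooth solenoidal field, and $(-\Delta)^s$ is the integral fractional Laplacian. We treat the three regimes studied by Bonito, Lei and Salgado \cite{BLS}, together with the local problem:
\begin{enumerate}[A.]
\item \emph{Jumps only}: $\iota=0$, $\boldsymbol\beta=\mathbf 0$ and $0<s<1$.
\item \emph{Jumps and drift}: $\iota=0$ and $\frac12\le s<1$.
\item \emph{Diffusion, jumps and drift}: $\iota=1$ and $0<s<1$.
\item \emph{The classical problem}: $\iota=1$ and the term $(-\Delta)^su$ is absent.
\end{enumerate}

Problem \eqref{eq:problem} describes the price of a perpetual American option on assets driven by a L\'evy process \cite{BL}. Finite element error estimates are proved in \cite{BLS} and, on graded meshes, in \cite{BNS}. To turn them into a bound on the work one must solve a variational inequality with $N$ unknowns. In \cite{BLS} this is done with a primal--dual active set method \cite{HIK} and inner Krylov iterations, and no bound on the work is given. Without the obstacle, multilevel methods reduce the error by a fixed factor with $\mathcal O(N)$ operations and a bounded number of products with the stiffness matrix; see \cite{BPX} for local operators and \cite{BNWX,FHMP} for the fractional Laplacian.

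Our aim is to prove that the same is true in the presence of an obstacle. In Cases A--D we obtain the following.
\begin{enumerate}[1.]
\item An iteration that converges linearly from every admissible initial guess, with a rate independent of the mesh, of $f$ and of $\chi$ (Theorems~\ref{thm:main} and~\ref{thm:drift}). No nondegeneracy, regularity of the contact set, or sign condition on the matrix entries is required.
\item A cost per step of $\mathcal O(N)$ operations and $\mathcal O(1)$ matrix--vector products, on quasi-uniform meshes and, if $d\ge2$, on meshes graded towards the boundary (Proposition~\ref{prop:cost}). On arbitrary shape-regular meshes we lose a power of the logarithm of the smallest element size.
\item A nested iteration that reaches the discretization error with a bounded number of steps on each mesh (Corollary~\ref{cor:nested}).
\end{enumerate}

To our knowledge these results are new even for the Laplacian with $d=2$ or $3$. Multigrid methods for obstacle problems go back to \cite{BC,HM,Mandel}; see \cite{GK} for a survey and \cite{BF} for a recent method. Kornhuber \cite{Kor} proved that monotone multigrid converges globally, and obtained asymptotic rates that apply once the discrete contact set has been found. Global rates are due to Tai \cite{Tai} and Badea \cite{Badea}. They degenerate like a power of the number of levels when $d=2$, and exponentially in the number of levels when $d=3$. For the Signorini problem, where only boundary nodes are constrained, optimal complexity was obtained in \cite{Sch}. In a different literature, Chen, Peng and Wang \cite{CPW} solve obstacle problems for graph Laplacians by a randomized algorithm whose cost is linear up to polylogarithmic factors.

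The difficulty is that a coarse correction is usually required to be admissible on the fine mesh. A single contact node then prevents every coarse basis function that covers it from moving down, although a point has very small capacity. We let coarse corrections violate the constraint, and charge them what it costs to repair the violation on finer levels. Thus each coarse node receives a convex function of one variable, in place of a residual and a bound. Passing piecewise quadratic functions through an elimination, and compressing them up to a rescaling of the variable, are ideas from \cite{CPW}, where they are used on trees. We use them on the overlapping hierarchy of \cite{BPX}, where Jensen's inequality decouples the coarse nodes. Two new ingredients remove all logarithms. The first is a stable decomposition in which nodal values carry margins that absorb the loss in Jensen's inequality (Theorem~\ref{thm:margins}). The second is a compression based on slopes, for which the size of a function depends only on the number of levels below its node (Lemma~\ref{lem:compress}).

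Section~\ref{sec:prelim} fixes the notation and describes the discrete problem and the hierarchy. Section~\ref{sec:stability} contains the two stability estimates on which the analysis rests. The method, its cost and its convergence are the subject of Section~\ref{sec:method}, and nested iteration is that of Section~\ref{sec:nested}. The results are theoretical: we count operations on real numbers, we do not optimize constants, and we report no computations.

\section{Notation and preliminaries}\label{sec:prelim}

We set $\nu:=s$ in Cases A and B, and $\nu:=1$ in Cases C and D. The relation $a\preceq b$ stands for $a\le Cb$, where $C$ depends only on $d$, $\nu$, $\Omega$, the shape regularity of the mesh, and the constants in the assumptions that are in force. If $a\preceq b\preceq a$ we write $a\asymp b$. After scaling, $\operatorname{diam}\Omega\le1$. We put $Q(x,\rho):=x+[-\rho,\rho]^d$. Since $\Omega$ is Lipschitz,
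\begin{equation}\label{eq:density}
 |Q(\xi,\rho)\setminus\Omega|\succeq\rho^d,\qquad \xi\notin\Omega,\ \rho>0.
\end{equation}

\subsection{Sobolev spaces and meshes}
Functions on $\Omega$ are extended by zero. The energy space $\mathcal V$ consists of the functions of $H^\nu(\R^d)$ that vanish outside $\Omega$, with
\[
 \|v\|^2:=\int_{\R^d}|\xi|^{2\nu}|\widehat v(\xi)|^2\,d\xi .
\]
This is a multiple of the Dirichlet integral if $\nu=1$, and of the Gagliardo integral if $\nu<1$. Hence $\|v^\pm\|\le\|v\|$, and $\sum_D|v|_{H^\nu(D)}^2\preceq\|v\|^2$ for any family of nonoverlapping sets $D$.

Let $\cT$ be a conforming, shape-regular, simplicial mesh of $\Omega$ in which touching elements have comparable diameters $h_T$. Its set of interior vertices is $\cX$, and $N:=\#\cX$. The space $\Vh\subset\mathcal V$ of continuous piecewise affine functions has the nodal basis $\{\varphi_x\}_{x\in\cX}$, and $\omega_x:=\operatorname{supp}\varphi_x$. There is a function $\mh:\R^d\to(0,\infty)$ with Lipschitz constant $\preceq1$ and $\mh\asymp h_T$ on each $T$. To obtain it, interpolate the largest diameter around each vertex and extend outside $\Omega$.

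We use two standard bounds. For $v_h\in\Vh$, and for Lipschitz $g$ vanishing outside $\Omega$,
\begin{gather}
 \sum_{T}h_T^{d+2-2\nu}\|\nabla v_h\|_{L^\infty(T)}^2\preceq\|v_h\|^2,\label{eq:inverse}\\
 \|g\|^2\preceq\sum_Th_T^{d-2\nu}\big(\|g\|_{L^\infty(T)}+h_T\|\nabla g\|_{L^\infty(T)}\big)^2.\label{eq:local}
\end{gather}
The first follows by scaling on each element. The second is trivial if $\nu=1$. If $\nu<1$, split the Gagliardo integral according to whether $|\xi-\zeta|<\epsilon\mh(\xi)$, with $\epsilon$ small. On the near part use $\nabla g$. On the far part $|\xi-\zeta|\succeq\mh(\xi)+\mh(\zeta)$, and we use $g(\xi)^2+g(\zeta)^2$; compare \cite{Fae}.

The next condition enters only the operation count.

\begin{assumption}[grading]\label{a:grading}
There is $\alpha\ge0$ such that, for $x\in\cX$ and $\mh(x)\le\rho\le1$, the cube $Q(x,\rho)$ contains $\succeq(\rho/\mh(x))^\alpha$ vertices $x'\in\cX$ with $\mh(x')\asymp\mh(x)$.
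\end{assumption}

Every mesh satisfies this with $\alpha=0$, and quasi-uniform meshes do with $\alpha=d$. Meshes graded towards $\partial\Omega$ as in \cite{BNS} do with $\alpha=d-1$, because their element size does not change in the directions along the boundary.

\subsection{The discrete obstacle problem}
Given arbitrary numbers $\chi_x\in[-\infty,\infty)$, let
\[
 \Kh:=\{v_h\in\Vh:\ v_h(x)\ge\chi_x\ \ \forall x\in\cX\}.
\]
Thin obstacles are therefore included. We seek $u_h\in\Kh$ with
\begin{equation}\label{eq:VI}
 \cA_h(u_h,v_h-u_h)\ge\langle f,v_h-u_h\rangle,\qquad\forall v_h\in\Kh .
\end{equation}
We need only the following about the operator, and we assume it from now on.

\begin{assumption}[bilinear form]\label{a:form}
For $v_h,w_h\in\Vh$ we have $\cA_h(v_h,v_h)\succeq\|v_h\|^2$ and $|\cA_h(v_h,w_h)|\preceq\|v_h\|\|w_h\|$.
\end{assumption}

The bilinear form $\cA$ of \eqref{eq:problem} has these properties in all four cases \cite[Section~2]{BLS}. Approximations of $\cA$, such as the Dunford--Taylor form of \cite{BLS} or the cluster approximation of \cite{AG}, are covered whenever they are uniformly bounded and coercive. By the Lions--Stampacchia theorem \cite{KS}, $u_h$ exists and is unique.

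Let $B$ be the symmetric part of $\cA_h$ and $\|v\|_B^2:=B(v,v)\asymp\|v\|^2$. For $v\in\Kh$ we measure the error by
\begin{equation}\label{eq:error}
 E(v):=\tfrac12\|v-u_h\|_B^2+\ell(v),\qquad \ell(v):=\cA_h(u_h,v-u_h)-\langle f,v-u_h\rangle\ge0 .
\end{equation}
If $\cA_h=B$, then $E(v)=J(v)-J(u_h)$, where $J(v):=\frac12B(v,v)-\langle f,v\rangle$.

\subsection{The auxiliary hierarchy}\label{sub:graph}
As in auxiliary space methods \cite{Xu,GWX}, the coarse levels are Cartesian, so $\cT$ need not come from a refinement process. Let $h_l:=2^{-l}$. A \emph{lattice node} $y$ of level $l(y)=l\ge0$ is a point of $h_l\Z^d$; the same point on different levels gives different nodes. Its multilinear hat function $\phi_y$ has support $Q(y,h_l)$. We call $y$ \emph{free} if $Q(y,h_l)\subset\overline\Omega$. No node of level $0$ is free. We now assign parents $z$ and weights $p_{yz}$.

\begin{enumerate}[$\bullet$]
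\item The vertices $x\in\cX$ are the \emph{leaves}. Let $l(x)$ be the smallest $l$ with $Q(x,2h_l)\subset\omega_x$, so that $h_{l(x)}\asymp\mh(x)$. The only parent of $x$ is a nearest lattice node $z(x)$ of level $l(x)$, with weight $1$. This node is free, since its support lies in $\omega_x$.
\item The parents of a free node $y$ are the lattice nodes $z$ of level $l(y)-1$ with $p_{yz}:=\phi_z(y)>0$. They satisfy $|z-y|_\infty\le h_{l(y)}$ and $p_{yz}\ge2^{-d}$.
\item All nonfree nodes are identified with a single \emph{root} $o$, and their weights are added.
\end{enumerate}

Let $\cZ$ be the set of free nodes that are ancestors of a leaf, and $\cY:=\cX\cup\cZ$. A node of $\cZ$ has at most $3^d$ children in $\cZ$ and at most one in $\cX$. For $y\in\cY$ we have $\sum_zp_{yz}=1$, and we define
\[
 w_y:=h_{l(y)}^{d-2\nu},\qquad \overline V_y:=\sum_zp_{yz}V_z,
\]
where $V$ is any family of numbers indexed by $\cY\cup\{o\}$. We always take $V_o=0$. The \emph{height} $j_y$ is $0$ for a leaf; otherwise it is one more than the largest height of a child. Heights do not exceed $\bar l:=\max_xl(x)\preceq1+|\log\min_Th_T|$. This graph depends only on the mesh and is built once. On a quasi-uniform mesh, arrays indexed by the lattices do this in $\mathcal O(N)$ operations.

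\begin{lemma}[size of the hierarchy]\label{lem:size}
If $y\in\cZ$, then $\mh\preceq h_{l(y)}$ on $Q(y,h_{l(y)})$. Under Assumption~\ref{a:grading}, the number of nodes of height $j$ is $\preceq2^{-\alpha j}N$.
\end{lemma}
\begin{proof}
Let $y\in\cZ$ have level $l$ and height $j$. It has a descendant $x\in\cX$ with $l(x)=l+j-1$. Summing the distances from child to parent gives $|x-y|_\infty\le h_l$. The first claim follows because $\mh(x)\asymp2^{-j}h_l$ and $\mh$ is Lipschitz. By Assumption~\ref{a:grading} there are $\succeq2^{\alpha j}$ vertices $x'$ with $|x'-y|\preceq h_l$ and $\mh(x')\asymp2^{-j}h_l$. For fixed $j$, a vertex $x'$ determines $l$, and then $y$, up to a bounded number of choices.
\end{proof}

\section{Stability of multilevel decompositions}\label{sec:stability}

We first show that the weighted increments along the graph control the energy norm. We then prove a converse, in a strengthened form that accounts for the constraint.

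\subsection{From the hierarchy to the mesh}

\begin{proposition}[synthesis]\label{prop:synthesis}
Given numbers $(V_y)_{y\in\cY}$, let $c_y:=V_y-\overline V_y$ and $v_h:=\sum_{x\in\cX}V_x\varphi_x$. Then
\[
 \|v_h\|^2\preceq S:=\sum_{y\in\cY}w_yc_y^2 .
\]
\end{proposition}
\begin{proof}
\step1 Let $\psi_l$ be the sum of $c_y\phi_y$ over the nodes $y\in\cZ$ of level $l$. Put $v_l:=\sum_{k\le l}\psi_k$ and $v:=\sum_l\psi_l$. If a point $z\in h_l\Z^d$ is interior to the support of a free node of level at most $l$, then $Q(z,h_l)$ lies in that support. Thus $v_l$ vanishes at the nonfree nodes of level $l$. By induction, $v_l(y)=V_y$ for the nodes $y\in\cZ$ of level $l$.

Multilinear splines satisfy $|\psi_l|_{H^\mu(\R^d)}\preceq h_l^{-\mu}\|\psi_l\|_{L^2}$ for $0\le\mu\le\frac54$. For $k\le l$, the inner product associated with $\|\cdot\|$ therefore obeys
\[
 |(\psi_k,\psi_l)|\le|\psi_k|_{H^{5\nu/4}}|\psi_l|_{H^{3\nu/4}}\preceq2^{-\nu(l-k)/4}\,h_k^{-\nu}\|\psi_k\|_{L^2}\,h_l^{-\nu}\|\psi_l\|_{L^2}.
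\]
Summing over $k$ and $l$ gives $\|v\|^2\preceq\sum_lh_l^{-2\nu}\|\psi_l\|_{L^2}^2\preceq S$.

\step2 Cover $\Omega$ by the maximal dyadic cubes $P$ whose side is at most $\epsilon\inf_P\mh$. Fix $\epsilon$ small. Then the side of $P$ is comparable to $\mh$ on $P$ and, by Lemma~\ref{lem:size}, $v$ is multilinear on $P$. Each element meets a bounded number of these cubes, and conversely. An inverse estimate on each cube yields
\begin{equation}\label{eq:gradv}
 \sum_Th_T^{d+2-2\nu}\|\nabla v\|_{L^\infty(T)}^2\preceq\sum_P|v|_{H^\nu(P)}^2\preceq S .
\end{equation}

\step3 For $x\in\cX$ we have $V_x=c_x+v_{l(x)}(z(x))$, and so
\[
 \zeta_x:=v_h(x)-v(x)=c_x+\big[v(z(x))-v(x)\big]-\sum_{l>l(x)}\psi_l(z(x)).
\]
The bracket is $\preceq\mh(x)\|\nabla v\|_{L^\infty(\omega_x)}$ in absolute value. A nonzero term of the last sum is a coefficient $c_y$, where $y$ is located at $z(x)$ and, by Lemma~\ref{lem:size}, $h_{l(y)}\asymp h_{l(x)}$. So there are boundedly many such terms, and each $y$ occurs for boundedly many $x$. With \eqref{eq:gradv} this shows $\sum_xw_x\zeta_x^2\preceq S$.

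The function $g:=v_h-v$ vanishes outside $\Omega$, and
\[
 \|g\|_{L^\infty(T)}+h_T\|\nabla g\|_{L^\infty(T)}\preceq h_T\|\nabla v\|_{L^\infty(T)}+\sum_{x\in T\cap\cX}|\zeta_x| .
\]
Now \eqref{eq:local} and \eqref{eq:gradv} give $\|g\|^2\preceq S$.
\end{proof}

\subsection{Decomposition with margins}
The following estimate is a simple case of a theorem of Dorronsoro \cite{Dor}.

\begin{lemma}[affine approximation]\label{lem:affine}
For $g\in H^\nu(\R^d)$ and a lattice node $y$, let $Q_y:=Q(y,5h_{l(y)})$ and
\[
 \delta_y^2:=\min_{A\ \mathrm{affine}}\ |Q_y|^{-1}\int_{Q_y}|g-A|^2 .
\]
Then $\sum_yh_{l(y)}^{d-2\nu}\delta_y^2\preceq\|g\|^2$, where the sum is over all lattice nodes.
\end{lemma}
\begin{proof}
Fix $l$ and split $g$ into its frequencies below and above $h_l^{-1}$. Apply the Bramble--Hilbert lemma to the first part and approximate the second by zero. Since the cubes of one level have bounded overlap,
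\[
 \sum_{l(y)=l}h_l^d\delta_y^2\preceq\int_{\R^d}\min\{1,h_l|\xi|\}^4|\widehat g(\xi)|^2\,d\xi .
\]
Finally, $\sum_lh_l^{-2\nu}\min\{1,h_l|\xi|\}^4\preceq|\xi|^{2\nu}$, because $0<\nu<2$.
\end{proof}

We attach to each node an interval $[a_y-m_y,a_y+m_y]$, with center $a_y$ and \emph{margin} $m_y\ge0$. At the root $a_o=m_o=0$. The \emph{defect} at $y\in\cY$ is
\begin{equation}\label{eq:defect}
 b_y:=|a_y-\overline a_y|+b_y',\qquad b_y':=\max_{z\ \text{parent of}\ y}\big(|a_z-\overline a_y|+m_z-m_y\big)^+ .
\end{equation}
With zero margins, $b_y'$ is a first difference of $a$. For $\nu=1$ and a smooth function, each level would then contribute the whole Dirichlet integral to $\sum_yw_yb_y^2$. Margins that grow from parent to child absorb these first differences. They must, however, vanish where the function does.

\begin{theorem}[decomposition with margins]\label{thm:margins}
For each $v_h\in\Vh$ there are centers and margins such that
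\[
 a_x=v_h(x),\quad m_x=|v_h(x)|\quad\forall x\in\cX,\qquad\text{and}\qquad\sum_{y\in\cY}w_yb_y^2\preceq\|v_h\|^2 .
\]
\end{theorem}
\begin{proof}
Let $g$ be $v_h^+$ or $v_h^-$. We construct centers and margins for $g$, with $a_x=m_x=g(x)$ at the leaves. Subtracting the two families of centers and adding the margins then proves the theorem, since the resulting defect is at most the sum of the two defects.

\step1 For $y\in\cZ$ let $A_y$ be the $L^2(Q(y,h_{l(y)}))$ projection of $g$ onto affine functions. With $|\cdot|_1$ the $\ell^1$ norm, define
\[
 a_y:=A_y(y),\qquad\gamma_y:=h_{l(y)}|\nabla A_y|_1,\qquad m_y:=(a_y-2\gamma_y)^+ .
\]
The number $a_y$ is the mean of $g$ over the cube, so $0\le m_y\le a_y$. For a leaf $x$ with parent $z$ this implies
\[
 b_x\le2|g(x)-a_z|\preceq\mh(x)\|\nabla v_h\|_{L^\infty(\omega_x)},
\]
and \eqref{eq:inverse} gives $\sum_xw_xb_x^2\preceq\|v_h\|^2$. By Lemma~\ref{lem:affine} and $\|g\|\le\|v_h\|$, it remains to prove that $b_y\preceq\delta_y$ for $y\in\cZ$.

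\step2 Fix $y\in\cZ$ of level $l$. Let $A$ be the minimizer in the definition of $\delta:=\delta_y$, and let $\gamma:=h_l|\nabla A|_1$. On any cube in $Q_y$ of side $2h_l$ or $4h_l$, the affine projection of $g$ differs from $A$ by $\mathcal O(\delta)$ in the maximum norm. Hence, for $y$ and any free parent $z$,
\begin{equation}\label{eq:expansions}
\begin{aligned}
 a_y&=A(y)+\mathcal O(\delta),&\qquad\gamma_y&=\gamma+\mathcal O(\delta),\\
 a_z&=A(z)+\mathcal O(\delta),&\gamma_z&=2\gamma+\mathcal O(\delta).
\end{aligned}
\end{equation}

Suppose that some parent of $y$ is not free. Then $Q(y,3h_l)$ contains a point outside $\Omega$. By \eqref{eq:density}, $g$ vanishes on a fixed fraction of $Q_y$. On a set of such measure the $L^2$ mean of an affine function controls its maximum over $Q_y$, so $\|A\|_{L^\infty(Q_y)}\preceq\delta$. All the quantities in \eqref{eq:defect} are then $\mathcal O(\delta)$.

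\step3 Suppose now that all parents are free. Multilinear interpolation reproduces $A$, so $\overline a_y=A(y)+\mathcal O(\delta)$ and $|a_y-\overline a_y|\preceq\delta$. Moreover $|A(z)-A(y)|\le\gamma$ for every parent $z$. From \eqref{eq:expansions} we obtain
\begin{align*}
 |a_z-\overline a_y|+m_z&\le\gamma+(A(y)-3\gamma)^++\mathcal O(\delta),\\
 m_y&=(A(y)-2\gamma)^++\mathcal O(\delta).
\end{align*}
If $A(y)\ge3\gamma$, the leading terms coincide and $b_y'\preceq\delta$.

If $A(y)<3\gamma$, we have $b_y'\le\gamma+\mathcal O(\delta)$, and we use the sign of $g$ as in Glaeser's inequality \cite{Gla}. Let $\varsigma$ be the vector of the signs of the components of $\nabla A$. The cube $Q(y-4h_l\varsigma,h_l)$ lies in $Q_y$, and the mean of $g$ over it is nonnegative. Therefore
\[
 0\le A(y)-4\gamma+\mathcal O(\delta)\le-\gamma+\mathcal O(\delta).
\]
This gives $\gamma\preceq\delta$, and again $b_y'\preceq\delta$.
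\end{proof}

\section{The multilevel method}\label{sec:method}

We begin with the functions that are passed between levels. We then define and analyze the method for symmetric problems, and finally add the drift.

\subsection{Local energies and their compression}
Let $\mathcal F$ be the class of $C^1$ functions $G:\R\to\R$ such that $G(0)\le0$ and $G'$ is nondecreasing, concave, and piecewise affine with finitely many knots. We store $G$ through $G(0)$ and the ordered list of the pieces of $G'$. By the \emph{slopes} of $G$ we mean the values of $G''$. The class is closed under sums with positive coefficients.

For $w>0$ the Moreau envelope of a convex function $F$ is
\begin{equation}\label{eq:moreau}
 M_wF(t):=\min_{t'\in\R}\Big\{\frac w2(t'-t)^2+F(t')\Big\},
\end{equation}
and the minimum is attained at $t'=t-(M_wF)'(t)/w$. If $F\in\mathcal F$, the graph of $(M_wF)'$ is the image of the graph of $F'$ under $(t',q)\mapsto(t'+q/w,q)$. A slope $\sigma$ thus becomes $\sigma w/(\sigma+w)$. It follows that $M_wF\in\mathcal F$, and that it is computed in time proportional to the number of pieces.

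For $K\ge1$ write $G^{[K]}(t):=G(Kt)/K$. If $G$ is convex and $G(0)\le0$, then
\begin{equation}\label{eq:scaling}
 G^{[K]}\le G^{[K']}\quad\text{for }K\le K',\qquad M_w\big(G^{[K]}\big)\le M_{Kw}\big(G^{[K]}\big)=(M_wG)^{[K]} .
\end{equation}
The first inequality is convexity between $0$ and $K't$. The identity is a change of variables in \eqref{eq:moreau}.

Given $G\in\mathcal F$ and $\kappa>1$, we compress $g:=G'$ as follows. Add $0$ to the knots and scan them from left to right. Retain the first knot, the last one, and $0$. Retain any other knot if the slope to its right is less than $1/\kappa$ times the slope to the right of the previously retained knot. Let $\widehat g$ be the piecewise affine interpolant of $g$ at the retained knots, with $\widehat g=g$ on the two unbounded intervals. Set
\[
 \mathcal C_\kappa G(t):=G(0)+\int_0^t\widehat g(\kappa t')\,dt' .
\]

\begin{lemma}[compression]\label{lem:compress}
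We have $\mathcal C_\kappa G\in\mathcal F$ and
\[
 G\le\mathcal C_\kappa G\le G^{[\kappa^2]} .
\]
If the positive slopes of $G$ lie in $[\sigma_0,\sigma_1]$, those of $\mathcal C_\kappa G$ are at least $\sigma_0$, and it has at most $4+\log(\sigma_1/\sigma_0)/\log\kappa$ knots.
\end{lemma}
\begin{proof}
The interpolant $\widehat g$ is nondecreasing and concave, and $\widehat g\le g$. The claims on slopes and knots follow from the construction. Between consecutive retained knots the slopes of $g$ differ by a factor of at most $\kappa$.

Let $t\ge0$, and let $a\in[0,t]$ be the last retained knot not exceeding $t$. Comparing slopes, we find
\[
 \widehat g(t)\ge g\big(a+(t-a)/\kappa\big)\ge g(t/\kappa).
\]
For $t\le0$, the comparison of slopes and the concavity of $g$ give
\[
 g(0)-\widehat g(t)\le\kappa\big(g(0)-g(t)\big)\le g(0)-g(\kappa t).
\]
Consequently, for either sign of $t$, the value $\widehat g(\kappa t)$ lies between $g(t)$ and $g(\kappa^2t)$. Integration from $0$ yields
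\[
 G(t)\le\mathcal C_\kappa G(t)\le G(0)+\kappa^{-2}\big(G(\kappa^2t)-G(0)\big),
\]
and it remains to use $G(0)\le0$.
\end{proof}

\subsection{The cycle and its cost}
Assume that $\cA_h=B$ is symmetric. One cycle maps $u^0\in\Kh$ to $u^1\in\Kh$ in four steps.

\begin{enumerate}[1.]
\item \emph{Residual}: For $x\in\cX$ let $r_x:=\langle f,\varphi_x\rangle-B(u^0,\varphi_x)$ and $t_x:=\chi_x-u^0(x)\le0$. Define $F_x(t):=-r_xt$ for $t\ge t_x$, and $F_x(t):=+\infty$ otherwise. Put $\widetilde G_x:=G_x:=M_{w_x}F_x$. Then
\[
 G_x'(t)=\min\{-r_x,\ w_x(t-t_x)\},
\]
so that $G_x\in\mathcal F$.

\item \emph{Restriction}: For $z\in\cZ$, in order of increasing height, compute
\[
 F_z:=\sum_yp_{yz}\widetilde G_y,\qquad G_z:=M_{w_z}F_z,\qquad\widetilde G_z:=\mathcal C_{\kappa_z}G_z,\qquad\kappa_z:=1+j_z^{-2},
\]
where the sum is over the children of $z$. At the root, put $\eta:=-\sum_yp_{yo}\widetilde G_y(0)\ge0$.

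\item \emph{Prolongation}: For $y\in\cY$, in order of decreasing height, compute
\[
 V_y:=\overline V_y-G_y'(\overline V_y)/w_y .
\]
Let $v_h:=\sum_xV_x\varphi_x$.

\item \emph{Line search}: Let $u^1$ minimize $J$ on the segment from $u^0$ to $u^0+v_h$.
\end{enumerate}

Since $V_x$ is the minimizer in \eqref{eq:moreau} for $F_x$, we have $V_x\ge t_x$. Thus $u^0+v_h$ and $u^1$ are admissible. The cycle has no parameters to be tuned. If there is no obstacle, all the functions are affine and it reduces to steepest descent with a BPX preconditioner.

\begin{proposition}[cost of a cycle]\label{prop:cost}
Under Assumption~\ref{a:grading}, a cycle requires two products with the matrix of $B$, and further operations and storage
\[
 \preceq N\sum_{j=0}^{\bar l}(1+j)^32^{-\alpha j} .
\]
This is $\mathcal O(N)$ if $\alpha>0$, and $\mathcal O(N\bar l^{\,4})$ on any mesh.
\end{proposition}
\begin{proof}
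The slopes of $G_y$ are at most $w_y$. We claim that the positive ones are at least $w_y/\rho_y$, with $\rho_y:=(1+4^d)^{j_y}$. This is clear for leaves. Let $z\in\cZ$ and assume the claim for its children $y$. By Lemma~\ref{lem:compress}, a positive slope $\sigma$ of $F_z$ is at least $2^{-d}w_y/\rho_y$ for some child $y$. Since $w_z\le2^dw_y$, the corresponding slope $\sigma'$ of $G_z$ satisfies
\[
 w_z/\sigma'=1+w_z/\sigma\le1+4^d\rho_y\le\rho_z,
\]
which proves the claim.

By Lemma~\ref{lem:compress}, $\widetilde G_z$ has $\preceq j_z/\log\kappa_z\preceq j_z^3$ knots. At a node $z\in\cZ$ we merge a bounded number of ordered lists of that length, and traverse the result a bounded number of times. The work at a leaf is bounded. We conclude by Lemma~\ref{lem:size}.
\end{proof}

\subsection{Convergence analysis}
We can now prove the main result.

\begin{theorem}[uniform convergence]\label{thm:main}
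Let $\cA_h$ be symmetric and satisfy Assumption~\ref{a:form}. There is $\varrho<1$, depending only on $d$, $\nu$, $\Omega$, the shape regularity, and the constants of that assumption, such that
\[
 J(u^1)-J(u_h)\le\varrho\,\big(J(u^0)-J(u_h)\big)
\]
for every $f$, every obstacle, and every $u^0\in\Kh$. Moreover, the number $\eta$ computed by the cycle satisfies $\eta\asymp J(u^0)-J(u_h)$.
\end{theorem}
\begin{proof}
Write $\langle r,v\rangle:=\sum_xr_xv(x)$, so that $J(u^0+v)=J(u^0)-\langle r,v\rangle+\frac12\|v\|_B^2$.

\step1 \emph{The cycle gains a multiple of $\eta$.} For $y\in\cY$, the choice of $V_y$, Jensen's inequality, and $G_y\le\widetilde G_y$ give
\[
 \frac{w_y}2(V_y-\overline V_y)^2+F_y(V_y)=G_y(\overline V_y)\le\sum_zp_{yz}\widetilde G_y(V_z).
\]
Sum over $y$. The right hand side becomes $\sum_{z\in\cZ}F_z(V_z)-\eta$, and the terms of $\cZ$ cancel. With $S$ as in Proposition~\ref{prop:synthesis}, we are left with
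\[
 \tfrac12S-\langle r,v_h\rangle\le-\eta .
\]
By that proposition, $\|v_h\|_B^2\le C_1S$ for some $C_1\ge1$. Comparing $u^1$ with $u^0+v_h/C_1$, we get
\begin{equation}\label{eq:gain}
 J(u^0)-J(u^1)\ge\frac1{C_1}\Big(\eta+\frac S2\Big)-\frac{S}{2C_1}=\frac\eta{C_1}.
\end{equation}

\step2 \emph{Compression costs a constant factor.} Let $F_y^\circ$, $G_y^\circ$ and $\eta^\circ$ be produced by the restriction step without compression. They are used only in the analysis. Put $K_j:=\prod_{i=1}^j(1+i^{-2})^2$, so that $K_j\le(\sinh\pi/\pi)^2<14$. We claim that
\[
 \widetilde G_y\le(G_y^\circ)^{[K_{j_y}]} .
\]
For leaves this is an identity. If it holds for the children of a node $z$ of height $j$, then \eqref{eq:scaling} gives first $F_z\le(F_z^\circ)^{[K_{j-1}]}$ and then $G_z\le(G_z^\circ)^{[K_{j-1}]}$. Lemma~\ref{lem:compress} completes the induction. Evaluating at $0$ we obtain
\begin{equation}\label{eq:14}
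 \eta\ge\eta^\circ/14 .
\end{equation}

\step3 \emph{A lower bound for $\eta^\circ$.} Let $e:=u_h-u^0$ and $0<\theta\le\frac12$. Apply Theorem~\ref{thm:margins} to $\theta e$. For a function $G$ and a node $z$ write
\[
 [G]_z:=\tfrac12\big(G(a_z+m_z)+G(a_z-m_z)\big).
\]
Fix $y\in\cY$ and let $t_\pm:=\overline a_y\pm(m_y+b_y')$. By \eqref{eq:defect}, the points $a_z\pm m_z$, with $z$ a parent of $y$, lie in $[t_-,t_+]$. With the weights $p_{yz}/2$ their barycenter is $\overline a_y$, the midpoint of this interval. Bounding the convex function $G_y^\circ$ by its chord, we deduce
\[
 \sum_zp_{yz}[G_y^\circ]_z\le\tfrac12\big(G_y^\circ(t_+)+G_y^\circ(t_-)\big)\le[F_y^\circ]_y+\frac{w_y}2b_y^2 .
\]
The last inequality is \eqref{eq:moreau} with $t'=a_y\pm m_y$, since $|t_\pm-(a_y\pm m_y)|\le b_y$.

Sum over $y$. The left hand side becomes $\sum_{z\in\cZ}[F_z^\circ]_z-\eta^\circ$, and the terms of $\cZ$ cancel once more. At a leaf, the two points $a_x\pm m_x$ are $0$ and $2\theta e(x)$. Both are at least $t_x$, because $u^0$ and $u_h$ are admissible and $2\theta\le1$. Hence $[F_x^\circ]_x=-\theta r_xe(x)$. Theorem~\ref{thm:margins} now gives a constant $C_2\ge2$ such that
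\[
 \eta^\circ\ge\theta\langle r,e\rangle-\frac{C_2}2\theta^2\|e\|_B^2 .
\]

\step4 \emph{Conclusion.} We have $\langle r,e\rangle=J(u^0)-J(u_h)+\frac12\|e\|_B^2$. The choice $\theta=1/C_2$ and \eqref{eq:14} therefore yield
\[
 \eta\ge\frac1{14C_2}\big(J(u^0)-J(u_h)\big).
\]
Together with \eqref{eq:gain}, this proves the contraction with $\varrho=1-(14C_1C_2)^{-1}$. Since $J(u^1)\ge J(u_h)$, estimate \eqref{eq:gain} also gives the upper bound for $\eta$.
\end{proof}

\begin{remark}[stopping criterion]
The equivalence $\eta\asymp E(u^0)$ provides a reliable and efficient estimator of the algebraic error at no extra cost.
\end{remark}

\begin{remark}[two obstacles]
The operation count relies on the concavity of $G'$, which comes from the constraint being one-sided. We make no claim on the cost for problems with two obstacles.
\end{remark}

\subsection{Operators with drift}
For a nonsymmetric form we use an inexact version of the Lions--Stampacchia iteration. Let $M\ge1$ be such that $|\cA_h(v,w)|\le M\|v\|_B\|w\|_B$, and set $\tau:=M^{-2}$. With $\varrho$ the constant of Theorem~\ref{thm:main} for $B$, fix an integer $n_0$ with $\varrho^{n_0}\le(\tau/6)^2$. Given $u^n\in\Kh$, define $u^{n+1}$ by applying $n_0$ cycles, starting from $u^n$, to the minimization over $\Kh$ of
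\begin{equation}\label{eq:inner}
 w\mapsto\tfrac12\|w-u^n\|_B^2+\tau\big(\cA_h(u^n,w-u^n)-\langle f,w-u^n\rangle\big).
\end{equation}
Both $\tau$ and $n_0$ can be chosen independently of the mesh, of $f$ and of the obstacle. A step costs $n_0$ cycles and one product with the matrix of $\cA_h$.

\begin{theorem}[uniform convergence with drift]\label{thm:drift}
Under Assumption~\ref{a:form}, for every $u^0\in\Kh$ the error \eqref{eq:error} satisfies
\[
 E(u^n)\le\tau^{-1}(1-\tau/2)^nE(u^0).
\]
In particular, if Assumption~\ref{a:grading} holds with $\alpha>0$, the error is reduced by a factor $\varepsilon\le\frac12$ with $\mathcal O(|\log\varepsilon|)$ matrix--vector products and $\mathcal O(N|\log\varepsilon|)$ other operations.
\end{theorem}
\begin{proof}
Let $\mathcal E(v):=\frac12\|v-u_h\|_B^2+\tau\ell(v)$, so that $\tau E\le\mathcal E\le E$ on $\Kh$. Put $e:=u^n-u_h$ and define $q\in\Vh$ by $B(q,\cdot)=B(e,\cdot)-\tau\cA_h(e,\cdot)$. Then
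\[
 \|e-q\|_B\le\tau M\|e\|_B\le\|e\|_B,\qquad\|q\|_B^2\le(1-2\tau+\tau^2M^2)\|e\|_B^2=(1-\tau)\|e\|_B^2 .
\]
Up to an additive constant, the functional in \eqref{eq:inner} is
\[
 \Phi(w):=\tfrac12\|w-u_h-q\|_B^2+\tau\ell(w)=\mathcal E(w)-B(w-u_h,q)+\tfrac12\|q\|_B^2 .
\]
It is nonnegative on $\Kh$, and $\Phi(u^n)\le\mathcal E(u^n)$. Its minimizer $w^*$ satisfies $\Phi(w^*)+\frac12\|w-w^*\|_B^2\le\Phi(w)$ for all $w\in\Kh$. Taking $w=u_h$ gives
\[
 \mathcal E(w^*)\le\tfrac12\|q\|_B^2\le(1-\tau)\,\mathcal E(u^n).
\]
Taking $w=u^{n+1}$ and using Theorem~\ref{thm:main} gives
\[
 \tfrac12\|u^{n+1}-w^*\|_B^2\le\Phi(u^{n+1})-\Phi(w^*)\le(\tau/6)^2\mathcal E(u^n).
\]
Since $\|q\|_B^2\le2\mathcal E(u^n)$, we conclude that
\[
 \mathcal E(u^{n+1})-\mathcal E(w^*)=\Phi(u^{n+1})-\Phi(w^*)+B(u^{n+1}-w^*,q)\le\Big(\frac{\tau^2}{36}+\frac\tau3\Big)\mathcal E(u^n).
\]
Thus $\mathcal E(u^{n+1})\le(1-\tau/2)\mathcal E(u^n)$. The operation count is Proposition~\ref{prop:cost}.
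\end{proof}

In Case D the matrices are sparse, and the whole cost is $\mathcal O(N|\log\varepsilon|)$. In the nonlocal cases the products cost what they do in the linear problem; see \cite{AG,BLS} for ways of evaluating them without forming a dense matrix.

\section{Nested iteration}\label{sec:nested}

We finally show that the discretization error is reached with a bounded number of steps per mesh. Let $\cT_0,\cT_1,\dots$ be nested quasi-uniform meshes of sizes $H_k\asymp2^{-k}$. On each of them use the exact form $\cA$ and $\chi_x=\chi(x)$. Denote the corresponding admissible sets, solutions, and errors \eqref{eq:error} by $\mathbb K_k$, $u_k$, and $E_k$. In this section hidden constants may depend on the data, and $(\cdot,\cdot)$ is the inner product of $L^2(\Omega)$.

\begin{assumption}[regularity]\label{a:regularity}
We have $f\in L^2(\Omega)$, and $\chi\in C^2(\overline\Omega)$ is negative on $\partial\Omega$. The Lagrange multiplier $\Lambda:=\cA(u,\cdot)-f$ of the solution $u$ of \eqref{eq:problem} belongs to $L^2(\Omega)$, with $\Lambda\ge0$ and $(\Lambda,u-\chi)=0$. For some $\sigma\in(0,1]$ there are $z_k\in\mathbb K_k$ with
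\[
 \|u-z_k\|^2+\|u-z_k\|_{L^2(\Omega)}\preceq H_k^{2\sigma}.
\]
\end{assumption}

These are the usual ingredients of an energy error estimate; see \cite{Falk} and \cite[Sections~3 and~4]{BLS}. The last one holds when $u$ has $\nu+\sigma$ derivatives in $L^2$ with $\sigma\le\nu$: take the positivity preserving interpolant of \cite{CN} and raise its nodal values, by $\mathcal O(H_k^2)$, to the obstacle. For the Laplacian on a convex polytope, $u\in H^2(\Omega)$ and the assumption holds with $\sigma=1$.

Start from any $v_0\in\mathbb K_0$. Given $v_{k-1}$, let $v_k^0\in\mathbb K_k$ have the interior nodal values $\max\{v_{k-1},\chi\}$. Let $v_k$ be the result of $n$ steps of the iteration of Theorem~\ref{thm:drift}, starting from $v_k^0$.

\begin{corollary}[discretization accuracy]\label{cor:nested}
Under Assumption~\ref{a:regularity} there is $n$, independent of $k$, such that
\[
 \|u-v_k\|\preceq H_k^\sigma,\qquad k\ge0 .
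\]
If $\cT_k$ has $N$ interior vertices, computing $v_k$ from the assembled problems takes a bounded number of matrix--vector products on each mesh and $\mathcal O(N)$ other operations in total. In Case D the total cost is $\mathcal O(N)$.
\end{corollary}
\begin{proof}
Let $\epsilon_k:=H_k^\sigma$ and $D(v):=\|v-u\|^2+|(\Lambda,v-u)|$.

\step1 Every $v\in\mathbb K_k$ satisfies $v\ge\chi-CH_k^2$ in $\Omega$. Hence $(\Lambda,v-u)=(\Lambda,v-\chi)\ge-C\epsilon_k^2$. Testing \eqref{eq:VI} with $z_k$ gives
\[
 \cA(u_k-u,u_k-u)+(\Lambda,u_k-u)\le\cA(u_k-u,z_k-u)+(\Lambda,z_k-u).
\]
These two facts imply $D(u_k)\preceq\epsilon_k^2$. For $v\in\mathbb K_k$ the linear part of $E_k$ is
\[
 \ell_k(v)=(\Lambda,v-u)-(\Lambda,u_k-u)+\cA(u_k-u,v-u_k),
\]
and therefore
\begin{equation}\label{eq:equiv}
 E_k(v)+\epsilon_k^2\asymp D(v)+\epsilon_k^2,\qquad v\in\mathbb K_k .
\end{equation}

\step2 The nodal values of $v_k^0-v_{k-1}$ are $\mathcal O(H_k^2)$. This function is thus $\mathcal O(H_k^2)$ in $L^2(\Omega)$ and $\mathcal O(H_k)$ in $\mathcal V$, so that $D(v_k^0)\preceq D(v_{k-1})+\epsilon_k^2$. By \eqref{eq:equiv} and Theorem~\ref{thm:drift},
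\[
 E_k(v_k)\le C(1-\tau/2)^n\big(E_{k-1}(v_{k-1})+\epsilon_k^2\big).
\]
Since $\epsilon_{k-1}\asymp\epsilon_k$, a sufficiently large fixed $n$ gives $E_k(v_k)\preceq\epsilon_k^2$ by induction. The error bound follows from \eqref{eq:equiv}. The cost follows from Proposition~\ref{prop:cost}, because the numbers of vertices grow geometrically.
\end{proof}

\end{document}
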